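\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Pa}{\mathcal P}
\newcommand{\var}{\operatorname{var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ep}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\set}[1]{\left\lbrace #1\right\rbrace}

\begin{document}
\title[Pseudolines and higher Bruhat orders]{Pseudolines, sign variation and higher Bruhat orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a constant $c$ such that the number of simple arrangements of $n$ pseudolines is $2^{(c+o(1))n^2}$.
More generally, for every $d\ge2$ the higher Bruhat order $B(n,d)$ has $2^{(c_d+o(1))n^d}$ elements for a constant $c_d$.
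We also show that rhombus tilings of a large regular $2k$-gon, and their analogues in higher dimensions, have a limiting entropy, and that these entropies determine $c_d$ as $k$ tends to infinity.
The main tool is a method, based on total positivity, for gluing pieces of zonotopal tilings.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
This paper concerns the growth of the number $B_n$ of commutation classes of maximal chains in the weak order on $S_n$.
The same number counts simple marked arrangements of $n$ pseudolines, primitive sorting networks, and rhombus tilings of a $2n$-gon with unit sides~\cite{Elnitsky,Knuth}.
Knuth~\cite{Knuth} proved that $\log B_n$ has order $n^2$.
(All logarithms are to base~$2$.)
Much later work has been devoted to the leading constant~\cite{CDFS,Dallant,DM,Felsner,FV}, and the best bounds known to us are
\[0.2721\le\liminf_{n\to\infty}\frac{\log B_n}{n^2}\le\limsup_{n\to\infty}\frac{\log B_n}{n^2}\le0.6496,\]
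from~\cite{CDFS} and~\cite{Dallant} respectively.
To our knowledge it has remained open whether there is a leading constant at all, that is, whether the lower and upper limits agree.

The question has an analogue in each dimension.
The higher Bruhat order $B(n,d)$ of Manin and Schechtman~\cite{MS} is the weak order when $d=1$ and has $B_n$ elements when $d=2$.
Its elements are the fine zonotopal tilings of a $d$-dimensional cyclic zonotope, or equivalently the $(d+1)$-signotopes~\cite{FW,Ziegler}.
For $d\ge2$ the logarithm of its size is known to have order $n^d$ (see~\cite{Balko,Ziegler}).
Our main result answers the question for every $d$.

\begin{theorem}
\label{main}
For every $d\ge2$ the limit
\[c_d=\lim_{n\to\infty}\frac{\log\#B(n,d)}{n^d}\]
exists.
In particular $B_n=2^{(c_2+o(1))n^2}$.
\end{theorem}

The lower bounds in~\cite{CDFS,DM,FV} come from arrangements built out of a few bundles of pseudolines, with no crossings inside a bundle.
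In Section~\ref{bundles} we define a set $\F_d(k,m)$ of objects with $k$ bundles of size $m$, by collapsing elements of $B(km,d)$.
When $d=2$ these are the rhombus tilings of a regular $2k$-gon of side $m$.
The entropy of such tilings, and its behavior for large $k$, were studied heuristically and numerically in~\cite{DWMB}.
The following theorem shows that bundles lose nothing in the limit.

\begin{theorem}
\label{bundle thm}
For $k>d\ge2$ the limit $\sigma_d(k)=\lim_{m\to\infty}m^{-d}\log\#\F_d(k,m)$ exists.
Furthermore there is a constant $K$, depending only on $d$, such that
\[\frac{\sigma_d(k)}{k^d}\le c_d\le\frac{\sigma_d(k)}{k^d}+K\,\frac{\log k}{k}.\]
\end{theorem}

The plan for proving that $\sigma_d(k)$ exists is borrowed from the variational principle of Cohn, Kenyon and Propp~\cite{CKP} for domino tilings.
One finds a limit shape which carries all of the entropy, cuts it into nearly flat patches, and glues many copies of the patches into a larger tiling.
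In~\cite{CKP} a tiling is described by a real-valued height function, and height functions are glued by taking maxima and minima.
Here the height function takes values in $\R^k$, and is constrained by a non-convex condition on sign changes which goes back to Leclerc and Zelevinsky~\cite{LZ}.
For $d\ge4$, a set of vertices satisfying this condition need not even extend to a tiling~\cite{GP}.

We avoid these obstacles by gluing continuous surfaces rather than tilings.
Two surfaces close to the same plane can be pushed onto a common staircase and joined there (Proposition~\ref{surgery}).
The small errors made in doing so are removed by applying a totally positive matrix close to the identity.
Finally, every complete surface can be rounded to a tiling (Proposition~\ref{discretize}).

The proof uses compactness, so it gives no rate of convergence, and it does not improve the numerical bounds on $c_2$.
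Theorem~\ref{main} also gives a growth constant for uniform oriented matroids of rank $3$ (Corollary~\ref{om}), but we do not know whether one exists in higher rank.

Sections~\ref{sep} and~\ref{tilings} contain background on sign variation and on zonotopal tilings.
In Section~\ref{bundles} we define the collapsing map and bound the size of its fibers.
Section~\ref{sheets} introduces the surfaces, which we call sheets, and Section~\ref{surg} shows how to glue them.
Theorems~\ref{main} and~\ref{bundle thm} are proved in Section~\ref{growth}, and Section~\ref{ex} discusses the planar case.

\section{Separated sets}
\label{sep}
In this section we collect the facts about sign variation that are needed later.
An integer $d\ge2$ is fixed throughout.
We write $|w|$ for the maximum norm of a vector, $\|g\|$ for the corresponding operator norm, and $\#X$ for the size of a finite set.

For $w\in\R^k$, let $\var(w)$ be the number of sign changes in $w$ after its zeros are deleted.
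Let $\var^+(w)$ be the largest number of sign changes obtainable by giving signs to the zeros.
Define
\[C=\set{w\in\R^k:\var(w)\le d-1},\qquad C^\delta=\set{w+e:w\in C,\ |e|\le\delta|w|}.\]
Thus $w\notin C$ exactly when $w$ has $d+1$ nonzero entries of alternating signs.
The set $C$ is closed, and is preserved by multiplication by scalars.
A set $\Sigma\subseteq\R^k$ is {\em separated} if $u-v\in C$ for all $u,v\in\Sigma$.
Each of the following operations takes separated sets to separated sets:
\begin{enumerate}
\item[(i) ]applying a weakly increasing function to each coordinate;
\item[(ii) ]replacing a block of consecutive coordinates by its sum;
\item[(iii) ]replacing a coordinate by several consecutive copies of itself.
\end{enumerate}

Given $t_1<\cdots<t_k$ with $k>d$, define $p_t:\R^k\to\R^d$ by
\[p_t(w)=\sum_{j=1}^k w_j\,(1,t_j,\ldots,t_j^{d-1}).\]

\begin{lemma}
\label{inj}
There is a constant $\Lambda$ such that $|w|\le\Lambda|p_t(w)|$ for all $w\in C$.
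In particular $p_t$ is one-to-one on every separated set.
\end{lemma}
\begin{proof}
If $w\in C$ is nonzero, then some polynomial $f$ of degree less than $d$ has $f(t_j)w_j>0$ whenever $w_j\ne0$.
The positive number $\sum_jf(t_j)w_j$ is a linear function of $p_t(w)$, so $p_t(w)\ne0$.
The unit vectors in $C$ form a compact set, and the lemma follows.
\end{proof}

A {\em cube of} a set $F\subseteq\Z^k$ is a unit lattice cube, of any dimension, all of whose vertices are in $F$.
Its {\em directions} are the coordinates which are not constant on it.
Let $\br{F}$ be the union of the cubes of $F$.

\begin{lemma}
\label{round}
If $F\subseteq\Z^k$ is separated then so is $\br{F}$.
\end{lemma}
\begin{proof}
Let $u,v\in\br{F}$.
In each coordinate with $u_j>v_j$, round $u_j$ up and $v_j$ down, and in the other coordinates do the opposite.
The resulting points $u'$ and $v'$ are in $F$, and $u'-v'$ has the same sign as $u-v$ wherever the latter is nonzero.
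\end{proof}

A square matrix is {\em totally positive} if all of its minors are positive.
For $0<q<1$ the matrix $(q^{(i-j)^2})$ is totally positive, so there are totally positive matrices arbitrarily close to the identity.
This example, and the following theorem of Gantmacher and Krein, can be found in~\cite{Pinkus}.

\begin{theorem}
\label{GK}
If $g$ is totally positive and $w\ne0$ then $\var^+(gw)\le\var(w)$.
\end{theorem}

\begin{corollary}
\label{robust}
Let $g$ be a totally positive $k\times k$ matrix with $k>d$.
There is a $\delta\in(0,1)$ with the following properties.
\begin{enumerate}
\item[(i) ]$g(C^\delta)\subseteq C$.
\item[(ii) ]If $w\in C$ and $D$ is a set of $d$ coordinates, then the restriction of $gw$ to $D$ has norm at least $\delta|w|$.
\end{enumerate}
\end{corollary}
\begin{proof}
The set $\set{y:\var^+(y)\le d-1}$ is open, is contained in $C$, and contains no vector with $d$ zero entries.
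By Theorem~\ref{GK} it contains the image under $g$ of the compact set of unit vectors in $C$.
Both assertions follow by scaling.
\end{proof}

\section{Zonotopal tilings}
\label{tilings}
In this section we quote the results about higher Bruhat orders that we use.
A detailed account is given in~\cite{DKK}.

The elements of $B(n,d)$ can be described~\cite{Ziegler} as the collections of $(d+1)$-subsets of $[n]=\set{1,\ldots,n}$ with the following property:
for each $(d+2)$-set $P$, the members contained in $P$ form an initial or final segment of the $(d+1)$-subsets of $P$ in lexicographic order.
Such a collection for $n$ is also one for $n+1$, so $\#B(n,d)$ is weakly increasing in $n$.

A set $F\subseteq\set{0,1}^n$ {\em shatters} $D\subseteq[n]$ if its restriction to $D$ is all of $\set{0,1}^D$.
It {\em strongly shatters} $D$ if it has a cube whose set of directions is $D$.
The following form of the Sauer--Shelah lemma and its reverse is in~\cite{BR}.

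\begin{theorem}
\label{sandwich}
For $F\subseteq\set{0,1}^n$, the number $\#F$ is at least the number of sets strongly shattered by $F$, and at most the number of sets shattered by $F$.
\end{theorem}

A separated set shatters no set of size $d+1$, so it has at most $\sum_{i\le d}\binom ni$ elements.
We call a separated subset $T$ of $\set{0,1}^n$ with exactly this many elements a {\em tiling}, and we call its $d$-dimensional cubes {\em tiles}.
The terminology is justified by the next theorem.
It combines the description of $B(n,d)$ by zonotopal tilings~\cite{DKK,Ziegler} with a theorem of Galashin and Postnikov~\cite[Theorem 2.7]{GP}.

\begin{theorem}
\label{bij}
Let $n>d$.
The tilings $T\subseteq\set{0,1}^n$ are in bijection with the elements of $B(n,d)$.
A tiling has exactly one tile for each set of $d$ directions.
For any $t_1<\cdots<t_n$, the images of the tiles under $p_t$ form a polyhedral subdivision of the zonotope $Z_t=p_t([0,1]^n)$, with vertex set $p_t(T)$.
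\end{theorem}

In particular $T$ contains $0$ and is connected by unit steps.

Consider a $d$-cube in $\Z^k$ or $\Z^n$ with directions $a_1<\cdots<a_d$.
For each $i$ it has two facets on which the coordinate $a_i$ is constant.
The {\em lower} one is the one where this coordinate is smaller if $d-i$ is even, and larger if $d-i$ is odd.
The other is {\em upper}.
By Lagrange interpolation, for every $t$ the lower facets are those whose images under $p_t$ face downward, with the last coordinate axis of $\R^d$ taken as vertical.
Any two lower facets of a cube meet in a {\em ridge} (a face of dimension $d-2$), and they determine the cube.

The bottom and the top of $Z_t$ each consist of the images of $\binom n{d-1}$ cubes of dimension $d-1$, and these cubes are the same for all tilings.
A lower facet of a tile is either on the bottom or is an upper facet of exactly one tile.
Write $c\prec c'$ if an upper facet of the tile $c$ is a lower facet of the tile $c'$.

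\begin{theorem}[see \cite{DKK,FW}]
\label{acyclic}
For every tiling, the relation $\prec$ is acyclic.
\end{theorem}

\section{Bundles}
\label{bundles}
In this section we show that collapsing a tiling onto $k$ bundles destroys little of its entropy when $k$ is large.

Let $k>d$ and $n=km$.
Divide $[n]$ into $k$ consecutive {\em bundles} of size $m$, and let $\pi:\R^n\to\R^k$ sum the coordinates in each bundle.
Define
\[\F_d(k,m)=\set{\pi(T):T\subseteq\set{0,1}^n\text{ is a tiling}}.\]
In the other direction, define $\iota:\set{0,\ldots,m}^k\to\set{0,1}^n$ by filling the $j$th bundle of $\iota(v)$ with $v_j$ ones followed by zeros.
Both maps preserve separation, and $\pi\iota(v)=v$.

From now on $p:\R^k\to\R^d$ is the map $p_t$ with $t_j=j$, the constant $\Lambda$ refers to this map, and $Z=p([0,1]^k)$.
A cube in $\set{0,1}^n$ is {\em transversal} if its directions lie in distinct bundles.
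The map $\pi$ takes a transversal $d$-cube isomorphically onto a $d$-cube, and takes lower facets to lower facets.

\begin{proposition}
\label{collapse}
Let $F\in\F_d(k,m)$.
\begin{enumerate}
\item[(i) ]$F$ is separated, contains $0$, and is connected by unit steps.
\item[(ii) ]$p$ maps $\br{F}$ bijectively onto $mZ$.
\item[(iii) ]$\binom kd m^d\le\#F\le\sum_{i\le d}\binom ki m^i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $F=\pi(T)$.
Assertion (i) follows from the same properties of $T$.

By Lemmas~\ref{inj} and~\ref{round}, $p$ is one-to-one on $\br F$.
Given $x\in[0,1]^n$ and $t_1<\cdots<t_n$, some point $y$ in a tile of $T$ has $p_t(y)=p_t(x)$.
Let each $t_i$ tend to the index of the bundle containing $i$.
By compactness, some point $y$ in a tile has $p\pi(y)=p\pi(x)$.
Thus the images of the tiles under $p\pi$ cover $mZ$.
The image of a non-transversal tile has dimension less than $d$, so the images of the transversal tiles already cover $mZ$.
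This proves (ii).

The volume of a zonotope is the sum of the volumes of the parallelotopes spanned by $d$ of its generators~\cite{Shephard}.
Hence the volumes of the images of the $\binom kdm^d$ transversal tiles add up to $\vol(mZ)$, and these images have disjoint interiors.
Fix a generic vector in $\R^d$.
Each image has a vertex at which this vector points into its interior, and different images give different vertices.
This proves the lower bound in (iii).
The upper bound follows from Theorem~\ref{sandwich}, because a set shattered by $\iota(F)$ has at most $d$ elements, no two in the same bundle.
\end{proof}

The next proof encodes a tiling by a sweep, in the spirit of the upper bounds in~\cite{Felsner,Knuth}, and then uses $\pi(T)$ to compress the code.
We use the standard estimate that a set with at most $r$ elements has at most $(er/s)^s$ subsets of size at most $s$, for $0<s\le r$.

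\begin{proposition}
\label{fiber}
There is a constant $K_0$, depending only on $d$, such that $\#B(n,d)\le2^{K_0n^d}$ and each $F\in\F_d(k,m)$ is the image of at most $(ek)^{K_0n^d/k}$ tilings.
\end{proposition}
\begin{proof}
We recover an unknown tiling $T$ by asking questions.
At each stage we know a set $I$ of tiles, initially empty.
The {\em front} consists of the $(d-1)$-cubes which are on the bottom or are upper facets of tiles in $I$, and which are not lower facets of tiles in $I$.
A {\em candidate} is a $d$-cube of $\set{0,1}^n$ all of whose lower facets are in the front.
We take the first candidate not yet asked about, in some fixed order, and ask whether it is a tile.
If it is, we add it to $I$.
The set $I$ is always closed downward under $\prec$.
If some tile is missing from $I$, then by Theorem~\ref{acyclic} some missing tile is a candidate.
Thus the answers determine $T$.

A generic vertical line through $Z_t$ passes through a chain of tiles $c_1\prec c_2\prec\cdots$, of which $I$ contains an initial segment.
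Such a line therefore meets exactly one member of the front.
It follows, by projecting vertically, that
\begin{equation}
\label{ridge}
\text{at each stage, a ridge lies in at most two members of the front.}
\end{equation}
Each candidate is determined by two members of the front which share a ridge.
At most $d\binom nd+\binom n{d-1}$ cubes ever enter the front, and by~\eqref{ridge} each creates at most $2(d-1)$ such pairs when it enters.
So there are $O(n^d)$ questions, which proves the first assertion.

Now suppose that $F=\pi(T)$ is known.
When asking about a candidate $c$, we guess that the answer is yes if and only if $c$ is transversal and $\pi(c)$ is a cube of $F$.
We claim that only $O(n^d/k)$ guesses are wrong.
The number of non-transversal tiles is at most $k\binom m2n^{d-2}\le n^d/k$, and this bounds the number of wrong guesses ``no.''

Let $c$ be a candidate with a wrong guess ``yes,'' and choose two lower facets $f$ and $f'$ of $c$.
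If neither ever leaves the front, then both are on the top of $Z_t$.
By~\eqref{ridge} this accounts for $O(n^{d-1})$ candidates, and $n^{d-1}\le n^d/k$.
Otherwise let $c_1$ be the first tile whose addition to $I$ removes one of them, say $f$.

Suppose that $c_1$ is transversal.
Then $\pi(c)$ and $\pi(c_1)$ are $d$-cubes of $F$ with the common lower facet $\pi(f)$.
Their images under $p$ overlap, so $\pi(c)=\pi(c_1)$ by Proposition~\ref{collapse}(ii).
Therefore the ridge $f\cap f'$ lies in a second lower facet of $c_1$.
Just before $c_1$ is added, this facet is in the front, as are $f$ and $f'$.
By~\eqref{ridge} it is $f'$.
Thus $c=c_1$, contradicting the assumption that the guess was wrong.

Hence $c_1$ is not transversal.
By~\eqref{ridge} again, $c_1$, $f$ and the ridge $f\cap f'$ determine $f'$, and so determine $c$.
Each non-transversal tile thus accounts for at most $2d(d-1)$ wrong guesses ``yes,'' and the claim is proved.

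Choose $K_0$ so that there are at most $K_0n^d$ questions and at most $K_0n^d/k$ wrong guesses.
The tiling $T$ is determined by $F$ together with the positions of the wrong guesses in the sequence of questions, and the bound follows.
\end{proof}

\section{Sheets}
\label{sheets}
In this section we define continuous analogues of the sets in $\F_d(k,m)$, and show how to pass from them back to tilings.
The integer $k>d$ is fixed.

A {\em sheet} over a set $\Omega\subseteq\R^d$ is a map $h:\Omega\to\R^k$ with separated image such that $p(h(x))=x$ for all $x$.
By Lemma~\ref{inj}, every sheet satisfies
\begin{equation}
\label{bilip}
\|p\|^{-1}|x-y|\le|h(x)-h(y)|\le\Lambda|x-y|.
\end{equation}
If $h$ is a sheet, $s>0$ and $p(v)=z$, then $x\mapsto(h(z+sx)-v)/s$ is a sheet on its domain.
Since $C$ is closed, the derivative of a sheet at an interior point, when it exists, is a linear sheet over $\R^d$.

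For $F\in\F_d(k,m)$, Lemma~\ref{round} and Proposition~\ref{collapse}(ii) give a sheet $h_F:Z\to[0,1]^k$, defined by requiring $mh_F(x)\in\br F$.
Every $v\in F$ has $v=mh_F(p(v)/m)$.

\begin{proposition}
\label{extend}
Every sheet $h:Z\to[0,1]^k$ extends to a sheet over $\R^d$.
\end{proposition}
\begin{proof}
Identify $f\in\R^d$ with a polynomial of degree less than $d$, so that the transpose of $p$ is given by $p^Tf=(f(1),\ldots,f(k))$.
Let $\Sigma$ be the set of points $h(x)+p^Tf$ such that $x\in Z$ maximizes the inner product with $f$ on $Z$.
Taking $f=0$ shows that $\Sigma$ contains $h(Z)$.
It is enough to prove that $\Sigma$ is separated and that $p(\Sigma)=\R^d$.

For $x$ and $f$ as above, $h(x)$ maximizes the inner product with $p^Tf$ on $[0,1]^k$.
Thus $h(x)_j=1$ if $f(j)>0$, and $h(x)_j=0$ if $f(j)<0$.
Let $w$ be the difference of the points given by $(x,f)$ and $(x',f')$.
If $f=f'$ then $w=h(x)-h(x')\in C$.
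Otherwise $w_j$ has the sign of $(f-f')(j)$ whenever the latter is nonzero.
A nonzero polynomial of degree less than $d$ cannot alternate weakly in sign at $d+1$ points, since its $d$th divided difference vanishes.
So again $w\in C$.

Given $y\in\R^d$, let $x$ minimize $(y-x)^T(pp^T)^{-1}(y-x)$ on $Z$, and put $f=(pp^T)^{-1}(y-x)$.
Then $x$ maximizes the inner product with $f$ on $Z$, and $p(h(x)+p^Tf)=y$.
\end{proof}

\begin{lemma}
\label{onto}
Let $\Phi:\R^d\to\R^d$ be continuous, with $|\Phi(x)-\Phi(y)|\ge\gamma|x-y|$ for some $\gamma>0$ and all $x,y$.
Then $\Phi$ is a homeomorphism onto $\R^d$.
Any continuous map $\Psi$ such that $\Psi-\Phi$ is bounded is also onto.
\end{lemma}
\begin{proof}
The image of $\Phi$ is closed, and it is open by invariance of domain.
The map $\Psi\circ\Phi^{-1}$ is at bounded distance from the identity, so it is onto by Brouwer's fixed point theorem.
\end{proof}

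Write $\lfloor v\rfloor$ for the vector obtained by rounding each coordinate of $v$ down.

\begin{proposition}
\label{discretize}
Let $\Sigma\subseteq\R^k$ be separated, with $p(\Sigma)=\R^d$.
If $V\subseteq\Sigma$ is finite and $\lfloor V\rfloor\subseteq\set{0,\ldots,m}^k$, then $\lfloor V\rfloor$ is contained in some member of $\F_d(k,m)$.
\end{proposition}
\begin{proof}
Let $h$ be the sheet over $\R^d$ whose image is $\Sigma$.
Let $n=km$, write $(j,l)$ for the $l$th coordinate in the $j$th bundle, and let $R:\R^k\to\R^n$ repeat each coordinate $m$ times.
Choose $\theta>0$ such that no point of $V$ has a coordinate in an interval $[l-3\theta,l)$ with $l\in\Z$.
Choose a totally positive $n\times n$ matrix $J$ with $|JRv-Rv|<\theta$ for all $v\in V$.
The map $y=JRh:\R^d\to\R^n$ is Lipschitz, and its image is separated.

The restriction of this image to any $d+1$ coordinates has measure zero in $\R^{d+1}$.
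We can therefore choose $b\in\R^n$, with $l-2\theta<b_{(j,l)}<l-\theta$, such that no $y(x)$ agrees with $b$ in $d+1$ coordinates.
For $x\in\R^d$, let $X(x)\in\set{0,1}^n$ have its ones in the coordinates where $y(x)$ exceeds $b$.
The set $T=X(\R^d)$ is separated, and $X(p(v))=\iota(\lfloor v\rfloor)$ for $v\in V$.

Let $D$ be a set of $d$ coordinates.
By Corollary~\ref{robust}(ii), \eqref{bilip} and Lemma~\ref{onto}, the restriction of $y$ to $D$ is a homeomorphism of $\R^d$ onto $\R^D$.
So some $y(x)$ agrees with $b$ on $D$, and then it agrees with $b$ in no other coordinate.
Near this $x$, the coordinates of $X$ outside $D$ are constant, while those in $D$ take all $2^d$ possible values.
Thus $T$ strongly shatters every set of size at most $d$.
By Theorem~\ref{sandwich}, $T$ is a tiling, and $\pi(T)$ contains $\lfloor V\rfloor$.
\end{proof}

\section{Surgery}
\label{surg}
This section is devoted to the following gluing result.

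\begin{proposition}
\label{surgery}
Let $E$ be a linear sheet over $\R^d$ and let $\eta,\delta\in(0,1)$.
There is an $\ep>0$ with the following property.
If $h_0$ and $h_1$ are sheets over $Q=[-1,1]^d$, each within $\ep$ of $E$ everywhere on $Q$, then there is a continuous map $\phi:Q\to\R^k$ such that
\begin{enumerate}
\item[(i) ]$\phi(x)=h_1(x)$ whenever $|x|\le1-\eta$;
\item[(ii) ]$|\phi(x)-h_0(x)|\le\delta(1-|x|)/(2\|p\|)$ for all $x\in Q$;
\item[(iii) ]$\phi(x)-\phi(y)\in C^\delta$ for all $x,y\in Q$.
\end{enumerate}
\end{proposition}

Since $C$ is not convex, we cannot simply average $h_0$ and $h_1$.
The next lemma shows that averaging does no harm once everything has been pushed onto a suitable staircase.

\begin{lemma}
\label{stair}
Let $E$ be a linear sheet over $\R^d$ and let $L,\mu>0$.
There exist $\ep\in(0,\mu]$ and continuous weakly increasing functions $\psi_1,\ldots,\psi_k$ such that the map $\psi(u)=(\psi_1(u_1),\ldots,\psi_k(u_k))$ has these properties:
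\begin{enumerate}
\item[(i) ]$|\psi(u)-u|\le2\mu$ whenever $|u|\le L$;
\item[(ii) ]the set of points within $\ep$ of $E(\R^d)$ is mapped by $\psi$ to a separated set.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J=\set{j_0<\cdots<j_d}$ be a set of coordinates.
No vector $w\in E(\R^d)$ has $(-1)^rw_{j_r}>0$ for all $r$.
By Gordan's theorem of the alternative, there are $\alpha_r\ge0$ with sum $1$ such that the linear form $\lambda_J(w)=\sum_r(-1)^r\alpha_rw_{j_r}$ vanishes on $E(\R^d)$.

For each $j$ choose a finite set $\Theta_j\subset\R$, with least element below $-L$, greatest element above $L$, and gaps less than $\mu$.
Making these choices generically, we can ensure that $\lambda_J(b)\ne0$ for every $J$ and every $b\in\Theta_1\times\cdots\times\Theta_k$.
Choose $\ep\in(0,\mu]$ so that $2\ep$ is smaller than all of the numbers $|\lambda_J(b)|$ and all of the gaps.
If $\Theta_j=\set{\theta_0<\theta_1<\cdots}$, let $\psi_j$ increase linearly from $\theta_{i-1}$ to $\theta_i$ on $[\theta_i-\ep,\theta_i+\ep]$ for each $i\ge1$, and be constant on the remaining intervals.
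Then (i) holds.

Suppose (ii) fails.
Then there are $u$ and $v$ within $\ep$ of $E(\R^d)$, and a set $J$, such that $(-1)^r(\psi(u)-\psi(v))_{j_r}>0$ for all $r$.
The interval between $u_{j_r}$ and $v_{j_r}$ must contain a point at distance less than $\ep$ from some $b_{j_r}\in\Theta_{j_r}$.
Hence
\[(-1)^r(u_{j_r}-b_{j_r})>-\ep\quad\text{and}\quad(-1)^r(v_{j_r}-b_{j_r})<\ep.\]
Multiplying by $\alpha_r$ and summing gives $\lambda_J(v)-\ep<\lambda_J(b)<\lambda_J(u)+\ep$.
Since $|\lambda_J(u)|$ and $|\lambda_J(v)|$ are at most $\ep$, this contradicts the choice of $\ep$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{surgery}]
Put $\beta=\eta/11$ and $\mu=\delta\beta/(12\|p\|)$.
Take $\ep$ and $\psi$ from Lemma~\ref{stair}, with $L=\|E\|+1$.
For $x\in Q$ and $i=0,1$ define
\[r(x)=\frac{|x|-1+\eta}{\beta},\qquad r_i(x)=\frac{|p\psi h_i(x)|-1+\eta}{\beta}.\]
Since $ph_i(x)=x$, we have $|r_i-r|\le2\mu\|p\|/\beta<1/4$.
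Let $\kappa(s)=\min(1,\max(0,s))$, and put
\[\chi_1=\tfrac12\kappa(r)+\tfrac12\kappa(r_1-2),\qquad\tau=\kappa(r-\tfrac92),\qquad\chi_0=\tfrac12\kappa(10-r)+\tfrac12\kappa(8-r_0).\]
Define
\[\phi=\begin{cases}
h_1+\chi_1\cdot(\psi h_1-h_1)&\text{where }r\le\frac92,\\
\psi\bigl((1-\tau)h_1+\tau h_0\bigr)&\text{where }\frac72\le r\le\frac{13}2,\\
h_0+\chi_0\cdot(\psi h_0-h_0)&\text{where }r\ge\frac{11}2.
\end{cases}\]
The first two formulas both give $\psi h_1$ where they overlap, and the last two both give $\psi h_0$.
So $\phi$ is well defined and continuous, and it is everywhere within $\ep+2\mu\le3\mu$ of $E$.

Where $r\le0$ we have $\chi_1=0$, which proves (i).
Where $r\ge10$, that is, where $|x|\ge1-\beta$, we have $\phi=h_0$.
Elsewhere $|\phi-h_0|\le4\mu<\delta\beta/(2\|p\|)$, which proves (ii).

To prove (iii), suppose first that $|r(x)-r(y)|>1/2$, so that $|x-y|>\beta/2$.
Then $\phi(x)-\phi(y)$ differs from $E(x-y)\in C$ by at most $6\mu=\delta\beta/(2\|p\|)$, and by~\eqref{bilip} this is at most $\delta|E(x-y)|$.

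Now suppose $|r(x)-r(y)|\le1/2$.
Then one of the three formulas applies at both points.
If it is the second, then $\phi(x)-\phi(y)\in C$ by Lemma~\ref{stair}(ii).
Suppose it is the first, and put
\[a=h_1(x)-h_1(y),\qquad a'=\psi h_1(x)-\psi h_1(y),\qquad w=(1-\chi_1(x))a+\chi_1(x)a'.\]
Each entry of $a'$ is zero or has the sign of the corresponding entry of $a$.
Thus $w\in C$, and $|w|$ is at least as large as both $(1-\chi_1(x))|a|$ and $\chi_1(x)|a'|$.
Furthermore
\begin{equation}
\label{err}
\phi(x)-\phi(y)=w+(\chi_1(x)-\chi_1(y))(\psi h_1(y)-h_1(y)).
\end{equation}
Either $r\le7/4$ at both points or $r\ge1$ at both points.
In the first case the second term of $\chi_1$ vanishes at both points, so $\chi_1(x)\le1/2$ and
\[|\chi_1(x)-\chi_1(y)|\le\frac{|x-y|}{2\beta}\le\frac{\|p\|\,|a|}{2\beta}\le\frac{\|p\|\,|w|}{\beta}.\]
In the second case the first term of $\chi_1$ is $1/2$ at both points, so $\chi_1(x)\ge1/2$ and
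\[|\chi_1(x)-\chi_1(y)|\le\frac{\|p\|\,|a'|}{2\beta}\le\frac{\|p\|\,|w|}{\beta}.\]
In either case the last term of~\eqref{err} has norm at most $2\mu\|p\|\,|w|/\beta\le\delta|w|$.
The third formula is handled in the same way, with $h_0$, $10-r$ and $10-r_0$ in place of $h_1$, $r$ and $r_1$.
\end{proof}

\section{Growth constants}
\label{growth}
In this section we prove Theorems~\ref{main} and~\ref{bundle thm}.
Fix $k>d$, abbreviate $\F_d(k,m)$ to $\F_m$, and let
\[\sigma=\limsup_{m\to\infty}m^{-d}\log\#\F_m.\]
This is finite by Proposition~\ref{fiber}.
Lemma~\ref{shape} finds a sheet near which this growth rate is attained, Lemma~\ref{patches} cuts the nearby tilings into patches, and Proposition~\ref{limit} assembles the patches into larger tilings.
The constants $K_1,K_2,K_3$ below depend only on $d$ and $k$.

For a sheet $h:Z\to[0,1]^k$, let $\F_m(h,\ep)$ be the set of $F\in\F_m$ such that $|h_F-h|\le\ep$ everywhere on $Z$.

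\begin{lemma}
\label{shape}
There is a sheet $h:Z\to[0,1]^k$ such that, for every $\ep>0$,
\[\limsup_{m\to\infty}m^{-d}\log\#\F_m(h,\ep)=\sigma.\]
\end{lemma}
\begin{proof}
By~\eqref{bilip} and the Arzel\`a--Ascoli theorem, the sheets $Z\to[0,1]^k$ form a compact space in the uniform norm.
If the lemma fails, this space is covered by finitely many balls, each with an upper limit less than $\sigma$.
That contradicts the definition of $\sigma$.
\end{proof}

Fix such a sheet $h$, and extend it over $\R^d$ by Proposition~\ref{extend}.
Write $Q(x,s)=\set{y:|y-x|\le s}$.
Suppose that $0<\eta<1/2$, and that $Q(x_a,s_a)$, for $a$ in a finite index set, are disjoint cubes in $Z$ with total volume at least $(1-\eta)\vol Z$.
The {\em patches} of $F\in\F_m$ are the sets
\[P_a(F)=\set{v\in F:p(v)/m\in Q(x_a,(1-\eta)s_a)}.\]

\begin{lemma}
\label{patches}
For every $\ep>0$ there are arbitrarily large $m$ for which some nonempty $\G\subseteq\F_m(h,\ep)$ has the following properties.
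\begin{enumerate}
\item[(i) ]For each $a$, all members of $\Pa_a=\set{P_a(F):F\in\G}$ have the same size $n_a$.
\item[(ii) ]$\sum_an_a\ge\bigl(\binom kd-K_1\eta\bigr)m^d$.
\item[(iii) ]$\sum_a\log\#\Pa_a\ge(\sigma-K_2\eta)m^d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S$ be the complement in $Z$ of the cubes $Q(x_a,(1-\eta)s_a)$.
Its volume is at most $(d+1)\eta\vol Z$, and its boundary has measure zero.
By Lemma~\ref{inj}, distinct points of a set $F\in\F_m$ have images under $p$ at distance at least $1/\Lambda$.
So for a suitable $K_1$ and all large $m$, at most $K_1\eta m^d$ points $v\in F$ have $p(v)$ within distance $\|p\|$ of $mS$.
With Proposition~\ref{collapse}(iii), this gives the lower bound in (ii) for the patches of any $F$.

If the patches of $F$ are known, then $F$ can be found by starting at $0$ and testing the $2k$ neighbors of each point found, since $F$ is connected.
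The result of the test for a neighbor $u$ is known in advance unless $p(u)\in mS$.
So at most $2kK_1\eta m^d$ tests are needed, and at most $2^{2kK_1\eta m^d}$ members of $\F_m$ have any given list of patches.

By Lemma~\ref{shape} there are arbitrarily large $m$ with $\log\#\F_m(h,\ep)\ge(\sigma-\eta)m^d$.
The number of possible lists of patch sizes is polynomial in $m$.
Thus for large such $m$ some subset $\G$ satisfying (i) has $\log\#\G\ge(\sigma-2\eta)m^d$.
Now (iii) holds with $K_2=2+2kK_1$.
\end{proof}

\begin{proposition}
\label{limit}
The sequence $m^{-d}\log\#\F_m$ converges to $\sigma$.
\end{proposition}
\begin{proof}
Fix $\eta\in(0,1/2)$.
By rescaling a totally positive matrix close to the identity, we obtain a totally positive $k\times k$ matrix $g$ with $\|g^{-1}\|\le1$ and $\|g\|\le1+\eta$.
Let $\delta$ be given by Corollary~\ref{robust}.

We first choose the cubes.
We use the theorems of Rademacher, Lebesgue and Vitali, for which see~\cite{EG}.
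Almost every interior point $x$ of $Z$ is a point of differentiability of $h$ and a Lebesgue point of its derivative $h'$.
For such an $x$, let $\ep(x)$ be given by Proposition~\ref{surgery} for the linear sheet $h'(x)$ and the numbers $\eta$ and $\delta$.
For all sufficiently small $s$, the cube $Q(x,s)$ lies in $Z$ and satisfies:
\begin{enumerate}
\item[(a) ]$|h(y)-h(x)-h'(x)(y-x)|\le\ep(x)s/2$ for all $y\in Q(x,s)$;
\item[(b) ]the points $y\in Q(x,s)$ at which $h'(y)$ exists and $\|h'(y)-h'(x)\|\le\ep(x)/2$ fill at least a fraction $1-\eta$ of its volume.
\end{enumerate}
By Vitali's covering theorem, finitely many disjoint such cubes $Q(x_a,s_a)$ have total volume at least $(1-\eta)\vol Z$.
Write $E_a=h'(x_a)$ and $\ep_a=\ep(x_a)$.
Apply Lemma~\ref{patches} with $\ep=\min_a\ep_as_a/2$, taking $m$ so large that $\eta ms_a\ge\|p\|$ for all $a$.
From now on $m$, $\G$ and the sets $\Pa_a$ are fixed.
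By (a), for each $F\in\G$ the sheet
\begin{equation}
\label{h1}
x\mapsto\bigl(h_F(x_a+s_ax)-h(x_a)\bigr)/s_a
\end{equation}
is within $\ep_a$ of $E_a$ on $[-1,1]^d$.

Next we choose places for the copies.
Let $N$ be a large integer and put $M=N/(1+2\eta)$.
Pack $Q(x_a,s_a)$ with a grid of $\lfloor M/m\rfloor^d$ cubes $Q(z,s)$, where $s=s_am/M$.
Call such a cube {\em good} if the sheet
\begin{equation}
\label{h0}
x\mapsto\bigl(h(z+sx)-h(z)\bigr)/s
\end{equation}
is within $\ep_a$ of $E_a$ on $[-1,1]^d$.
If $y$ is an interior point of $Q(x_a,s_a)$ as in (b), then for all large $N$ it lies in a grid cube, and this cube is good because $h$ is differentiable at $y$.
So by Fatou's lemma, when $N$ is large, each $Q(x_a,s_a)$ contains at least $\lambda=\lceil(1-2\eta)(M/m)^d\rceil$ good cubes.
Select exactly $\lambda$ of them for each $a$.

Now we glue.
For each selected cube $Q(z,s)$ in $Q(x_a,s_a)$, choose any patch $P_z\in\Pa_a$, and some $F\in\G$ with $P_a(F)=P_z$.
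Apply Proposition~\ref{surgery}, with~\eqref{h0} as $h_0$ and~\eqref{h1} as $h_1$, to obtain a map $\phi_z$.
Define $\phi:\R^d\to\R^k$ by $\phi(z+sx)=h(z)+s\phi_z(x)$ on each selected cube, and by $\phi=h$ elsewhere.
By Proposition~\ref{surgery}(ii), $\phi$ is continuous and $\phi-h$ is bounded.

We claim that $\phi(x)-\phi(y)\in C^\delta$ for all $x$ and $y$.
If the two points lie in a common selected cube, this is Proposition~\ref{surgery}(iii).
If not, Proposition~\ref{surgery}(ii) shows that $|\phi-h|$ is at most $\delta|x-y|/(2\|p\|)$ at each of them.
By~\eqref{bilip}, $\phi(x)-\phi(y)$ then differs from $h(x)-h(y)$ by at most $\delta|h(x)-h(y)|$, proving the claim.

By Corollary~\ref{robust}(i), the set $\Sigma=Mg\phi(\R^d)$ is separated.
Since $g(C)\subseteq C$, Lemma~\ref{inj} and~\eqref{bilip} show that $pgh$ satisfies the hypothesis of Lemma~\ref{onto}.
The map $pg\phi$ is at bounded distance from $pgh$, so $p(\Sigma)=\R^d$.

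By Proposition~\ref{surgery}(i), for each $z$ and each $v\in P_z$ the set $M\phi(\R^d)$ contains the point
\[u(z,v)=v-mh(x_a)+Mh(z).\]
Consider all of the pairs $(z,v)$ which arise from all choices of patches.
Any two of them give points at distance at least $1$.
This is clear if they have the same $z$.
Otherwise it holds because $pu(z,v)$ lies in $MQ(z,s)$, at distance at least $\eta ms_a\ge\|p\|$ from the boundary.
Since $\|g^{-1}\|\le1$, the map $(z,v)\mapsto\lfloor gu(z,v)\rfloor$ is one-to-one on these pairs.
Also $u(z,v)\in[-m,M+m]^k$ and $g$ has positive entries, so for large $N$ the set
\[U=\set{\lfloor gu(z,v)\rfloor+(2m,\ldots,2m):z\text{ selected},\ v\in P_z}\]
lies in $\set{0,\ldots,N}^k$.
By Proposition~\ref{discretize}, applied to a translate of $\Sigma$, the set $U$ is contained in a member of $\F_N$.

It remains to count.
Different choices of the patches $P_z$ give different sets $U$, and each $U$ has $\lambda\sum_an_a$ elements.
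Put $\rho=(1-2\eta)(1+2\eta)^{-d}$, so that $\lambda m^d\ge\rho N^d$.
By Lemma~\ref{patches}, there are at least $2^{\rho(\sigma-K_2\eta)N^d}$ sets $U$, each of size at least $\rho\bigl(\binom kd-K_1\eta\bigr)N^d$.
By Proposition~\ref{collapse}(iii), for large $N$ a member $F$ of $\F_N$ has at most $\bigl(\binom kd+\eta\bigr)N^d$ elements.
So for a suitable $K_3$ we have $\#F\le K_3N^d$, and $\#(F\setminus U)\le K_3\eta N^d$ whenever $U\subseteq F$.
Thus $F$ contains at most $(e/\eta)^{K_3\eta N^d}$ of the sets $U$.
We conclude that
\[\liminf_{N\to\infty}N^{-d}\log\#\F_N\ge\rho(\sigma-K_2\eta)-K_3\eta\log(e/\eta).\]
The right side tends to $\sigma$ as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{bundle thm}]
Proposition~\ref{limit} shows that $\sigma_d(k)$ exists.
By Theorem~\ref{bij} and Proposition~\ref{fiber},
\[\log\#\F_d(k,m)\le\log\#B(km,d)\le\log\#\F_d(k,m)+K_0(km)^d\,\frac{\log(ek)}k.\]
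Since $\#B(n,d)$ is weakly increasing in $n$, it follows that
\[\frac{\sigma_d(k)}{k^d}\le\liminf_{n\to\infty}\frac{\log\#B(n,d)}{n^d}\le\limsup_{n\to\infty}\frac{\log\#B(n,d)}{n^d}\le\frac{\sigma_d(k)}{k^d}+K_0\frac{\log(ek)}k.\]
The two middle terms do not depend on $k$, so letting $k\to\infty$ shows that they are equal.
This proves Theorem~\ref{main}, and the same inequalities then prove Theorem~\ref{bundle thm}.
\end{proof}

\section{Examples}
\label{ex}
We finish with some comments on the case $d=2$.
Each $F\in\F_2(k,m)$ determines, and is determined by, a tiling of the $2k$-gon $mZ$ by the parallelograms which are the images of its squares.
Conversely, such a tiling is dual to a wiring diagram for the permutation which reverses the order of the $k$ bundles and preserves the order within each~\cite{Elnitsky}.
Appending the missing crossings inside each bundle gives an element of $B(km,2)$ which collapses to the given tiling.
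These diagrams do not depend on the shape of the polygon, so $\#\F_2(k,m)$ is the number of rhombus tilings of the regular $2k$-gon of side $m$.

For $k=3$, MacMahon's formula for plane partitions in a box gives
\[\sigma_2(3)=\tfrac92\log3-6=1.132\ldots,\]
the quantity behind the lower bound of Felsner and Valtr~\cite{FV}.
For general $k$ a tiling has $\binom k2m^2$ rhombi.
Theorem~\ref{bundle thm} therefore says that the entropy per rhombus, $\sigma_2(k)/\binom k2$, exists for each $k$ and converges to $2c_2$.
Thus one obtains the same entropy per rhombus by letting the sides grow first and then the number of directions, as by keeping the sides of length $1$.

Finally, every uniform oriented matroid of rank $3$ on $[n]$ is obtained from a simple marked arrangement of $n$ pseudolines by relabeling and reorientation, and at most two marked arrangements give the same oriented matroid (see~\cite{Knuth} and~\cite[Chapter 6]{OM}).
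So the number of these oriented matroids is within a factor $2^{O(n\log n)}$ of $B_n$, and Theorem~\ref{main} has the following consequence.

\begin{corollary}
\label{om}
The number of uniform oriented matroids of rank $3$ on $n$ elements, labeled or up to isomorphism, is $2^{(c_2+o(1))n^2}$.
\end{corollary}

\end{document}
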